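\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{question}[theorem]{Question}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ew}{\varepsilon}
\newcommand{\tb}{\bar{t}}
\newcommand{\ul}{\underline}
\newcommand{\wh}{\widehat}

\begin{document}

\title[Two Rules and Four Pairs]{Rewriting Systems with Two Rules and the \\ Post Correspondence Problem with Four Pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
We study how small the classical undecidable problems about words can be made. The Post correspondence problem is known to be decidable for two pairs of words and undecidable for five, while accessibility in a string rewriting system is decidable for one rule and can be undecidable for three. We construct a system with two rules whose accessibility and common descendant problems are undecidable, and we prove that the Post correspondence problem is undecidable for four pairs. It follows that mortality is undecidable for five $3 \times 3$ integer matrices. We leave open the case of three pairs.
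\end{abstract}

\section{Introduction}\label{sec_intro}

This paper concerns the \textit{Post correspondence problem}, which asks of a finite list of pairs of words whether some non-empty sequence of the pairs spells the same word in both coordinates. Post \cite{Post} proved it undecidable, and it has become the usual starting point for undecidability proofs about semigroups, matrices and formal languages. The size of the examples produced by such proofs depends on the number of pairs, so there has been long-standing interest in how few pairs are needed.

For two pairs the problem is decidable, by a theorem of Ehrenfeucht, Karhum\"aki and Rozenberg \cite{EKR}. In the other direction, Claus \cite{Claus} reduced the \textit{accessibility problem} for a string rewriting (or \textit{semi-Thue}) system with $n$ rules to the correspondence problem with $n+4$ pairs. Matiyasevich and S\'enizergues \cite{MS} showed that accessibility, and also the \textit{common descendant problem}, can be undecidable with three rules, which gives seven pairs. Neary \cite{Neary} used tag systems to reach five pairs. (A preprint of that work announced four, but the published theorem is for five.) To our knowledge these are the best bounds to date, leaving open the cases of two rules and of three and four pairs.

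Here we settle two of these cases. We construct a system with \textit{two} rules for which both the accessibility problem and the common descendant problem are undecidable (Theorem~\ref{thm_tworules}); for accessibility this is best possible. Our main theorem is that the Post correspondence problem is undecidable for \textit{four} pairs of binary words (Theorem~\ref{thm_pcp}).

The method has parallels in the work of Gray and Kambites \cite{GK} on special inverse monoids. They describe a Sch\"utzenberger graph, up to finitely many edges, as a union of overlapping copies of one fixed graph, which they call \textit{blocks} \cite[Section~4]{GK}. They also split each generator of a group into two letters, so that the relations of the group take effect only along selected paths \cite[Section~6]{GK}. The resulting graph is identified by comparison with an explicit model: closure of the model under the relations shows that nothing else can be generated, and explicit derivations show that the whole model is generated. We need no theorem about inverse monoids, but our argument has a similar shape. One of our rules deletes the relator of a one-relator group. The other attaches a block, but only at places where the two halves of a split generator are being held apart. Every derivation is then confined to a union of blocks, whose roots form a submonoid with undecidable membership problem.

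Several ingredients are borrowed. The undecidable submonoid is due to Lohrey and Steinberg \cite{LS}, and the positive one-relator group containing it to Foniqi, Gray and Nyberg-Brodda \cite{FGN}. The use of conjugates $tnt^{-1}$ to single out a submonoid, and of a product of individually removable factors to store many instructions in one word, comes from Gray \cite{Gray}. Obtaining inverses from overlaps of a positive relator is as in Perrin and Schupp \cite{PS}, and making one erasing rule do the work of several goes back at least to Geffert \cite{Geffert}. Our correspondence instances have two copying pairs and one pair for each rule, as in \cite{Claus}; the saving is that the rules themselves start and finish the solution.

There are six further sections. Section~\ref{sec_prelim} sets up notation and introduces the group. Section~\ref{sec_keys} defines our rewriting systems and exhibits the derivations we need. Section~\ref{sec_blocks} uses blocks to limit what can be derived, and Section~\ref{sec_two} combines these two halves to prove the theorem on two rules. Section~\ref{sec_pcp} converts the systems into instances with four pairs. Lastly, Section~\ref{sec_mortal} records a consequence for products of matrices.

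\section{Rewriting Systems and a One-Relator Group}\label{sec_prelim}

In this section we recall the problems to be studied and collect two facts about a particular group.

We write $\ew$ for the empty word. A \textit{rewriting system} is a finite set of \textit{rules} $x \to y$, where $x$ and $y$ are words. Applying the rule to a word means replacing one occurrence of the factor $x$ by $y$. If $w'$ is obtained from $w$ by zero or more applications of rules, we write $w \to^* w'$ and call $w'$ a \textit{descendant} of $w$. The \textit{accessibility problem} asks whether $w \to^* w'$ for given $w$ and $w'$, and the \textit{common descendant problem} asks whether some word is a descendant of both. With a single rule, length varies monotonically along every derivation, so accessibility can be decided by a finite search.

An instance of the \textit{Post correspondence problem} with $n$ pairs is a list $(x_1,y_1), \dots, (x_n,y_n)$ of pairs of words. We call $x_i$ the \textit{top} and $y_i$ the \textit{bottom} of the $i$th pair. A \textit{solution} is a non-empty sequence $i_1, \dots, i_j$ with $x_{i_1} \cdots x_{i_j} = y_{i_1} \cdots y_{i_j}$. As in the usual formulation by a pair of morphisms, the words may be empty; exactly one of the eight words in our instances will be.

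For the rest of the paper, let
$$r \ = \ (baa)^2 (aab)^2 \ = \ baabaaaabaab,$$
and let $H$ be the monoid with presentation $\langle a, b \mid r = 1 \rangle$. The following is due to Foniqi, Gray and Nyberg-Brodda \cite{FGN}. We include a short deduction from the theorem of Lohrey and Steinberg \cite{LS} that the right-angled Artin group $A(P_4)$ of the path on four vertices contains a fixed finitely generated submonoid with undecidable membership problem.

\begin{proposition}\label{prop_group}
The monoid $H$ is a group, and has a finitely generated submonoid $N$ with undecidable membership problem.
\end{proposition}
\begin{proof}
Since $r$ begins and ends with $b$, the element $b$ is invertible. So then is $aabaaaabaa$, and hence so is $a$. Thus $H$ is the group with the same presentation. In the generators $x = ba^2$ and $y = a$ the relator becomes $x^2y^2x^2y^{-2}$. So $H$ is obtained from the Klein bottle group $L = \langle \xi, \eta \mid \xi\eta\xi\eta^{-1} = 1 \rangle$ by freely adjoining square roots $x$ of $\xi$ and $y$ of $\eta$.

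Freely adjoining a square root $z$ of an element $g$ of infinite order in a group $\Gamma$ gives a group containing $\Gamma *_{\langle g \rangle} z\Gamma z^{-1}$ with index two. Applying this twice, we see that $H$ contains
$$xLx^{-1} *_{\langle \xi \rangle} L *_{\langle \eta \rangle} yLy^{-1}.$$
The subgroup $A = \langle \xi, \eta^2 \rangle$ of $L$ is free abelian of rank two, contains $\langle \xi \rangle$, and meets $\langle \eta \rangle$ in $\langle \eta^2 \rangle$. By the normal form theorem for amalgams, $H$ therefore contains $xAx^{-1} *_{\langle \xi \rangle} A *_{\langle \eta^2 \rangle} yAy^{-1}$. This is $A(P_4)$, with vertices $x\eta^2x^{-1}$, $\xi$, $\eta^2$ and $y \xi y^{-1}$.
\end{proof}

We say that $(w,w^*)$ is a \textit{cancelling pair} if $w$ and $w^*$ are words over $\{a,b\}$ and $ww^*$ can be reduced to $\ew$ by repeatedly deleting factors equal to $r$. In this case $w^*$ represents the inverse of $w$ in $H$.

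\begin{lemma}\label{lemma_pairs}
Given an element of $H$, one can compute a cancelling pair $(w,w^*)$ such that $w$ represents that element.
\end{lemma}
\begin{proof}
Any factorisation $r = ww^*$ gives a cancelling pair. If $(w_1,w_1^*)$ and $(w_2,w_2^*)$ are cancelling pairs then so is $(w_1w_2, w_2^*w_1^*)$. So it suffices to express $a$ and $b$ in $H$ as products of prefixes of $r$. Now $b$ is a prefix, and $a = (baabaaaabaa)(ba)$ in $H$.
\end{proof}

We fix cancelling pairs $(n_0,n_0^*), \dots, (n_k,n_k^*)$ such that $n_0 = n_0^* = \ew$ and the $n_i$ generate $N$. We shall not distinguish in notation between a word over $\{a,b\}$ and the element of $H$ it represents, where the context makes clear which is meant.

\section{Keys and Derivations}\label{sec_keys}

Throughout this section and the next, $(m,m^*)$ is a fixed cancelling pair. We shall associate to it a system $S_m$ with two rules over the alphabet $\Sigma = \{a,c,p,s\}$.

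Put $t = cc$. For a word $w$ over $\{a,b\}$, let $\ul{w}$ be obtained by replacing every $b$ with $tcpst$, and set $u = \ul{r}$. Since $r$ begins and ends with $b$ we may write
$$u \ = \ t\,v\,t \ = \ tcp\,f,$$
where $v$ begins with $cp$ and ends with $s$, and $f$ begins with $s$. Notice that in both $u$ and $v$, every $p$ is immediately followed by $s$ and every $s$ is immediately preceded by $p$. Define
$$\tb = tvtvt, \qquad X = tcp \ t\tb \ f, \qquad P = cvc \, \tb \, t t, \qquad Q = uP.$$
The word $\tb$ will serve as an inverse for $t$. The word $X$, which we call a \textit{key}, is a copy of $u$ in which the first $p$ and the first $s$ are held apart.

For a word $w = w_1 \cdots w_j$ with $w_i \in \{a,b\}$, put
$$\wh{w} \ = \ X \, \ul{w_1} \, X \, \ul{w_2} \, X \cdots X \, \ul{w_j} \, X,$$
so that in particular $\wh{\ew} = X$. For words $w, w'$ over $\{a,b\}$ and $J$ over $\Sigma$, put
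$$E(w,J,w') \ = \ t \, \wh{w} \, \tb \ J \ t \, \wh{w'} \, \tb.$$
Finally, let
\begin{align}
V \ &= \ \wh{r} \cdot E(n_0,X,n_0^*) \cdots E(n_k,X,n_k^*) \cdot E(m,Q,m^*), \label{eq_V} \\
Y \ &= \ c \, X \, vtvt \, V \, tc. \label{eq_Y}
\end{align}
By the \textit{factors of $V$} we shall mean the $k+3$ words displayed in \eqref{eq_V}. Writing $W = tt \, X \, vtvt$, we have
\begin{equation}\label{eq_tcY}
tc \, Y \ = \ W \, V \, tc.
\end{equation}

\begin{definition}
The system $S_m$ has the two rules
$$u \to \ew \qquad \text{and} \qquad pc \to Ypc.$$
We write $w \Rightarrow w'$ if $w'$ can be derived from $w$ without ever deleting an occurrence of $u$ which is immediately followed by $p$.
\end{definition}

The restriction in the definition of $\Rightarrow$ will matter only in Section~\ref{sec_pcp}. Clearly $w \Rightarrow w'$ implies $xwz \Rightarrow xw'z$, provided $z$ does not begin with $p$. All of the words $t$, $v$, $\tb$, $f$, $\ul{a}$, $\ul{b}$ and $X$ begin with letters other than $p$, so this proviso is met wherever we use it below.

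\begin{lemma}\label{lemma_erase}
Let $J$ be one of $t\tb$, $\tb t$, $X$, $W$ and $Q$, or a factor of $V$. Then $J \Rightarrow \ew$, using only the first rule.
\end{lemma}
\begin{proof}
We have $t\tb = t \, u \, vt \Rightarrow tvt = u$ and $\tb t = tv \, u \, t \Rightarrow u$, and of course $u \Rightarrow \ew$. Hence $X \Rightarrow tcpf = u \Rightarrow \ew$ and $W \Rightarrow t\tb \Rightarrow \ew$. Next,
$$Q \ = \ u \, cvc \, (\tb t) \, t \ \Rightarrow \ u \, cvc \, t \ = \ tvc \, u \, c \ \Rightarrow \ tvcc \ = \ u \ \Rightarrow \ \ew.$$
Erasing keys gives $\wh{w} \Rightarrow \ul{w}$ for every $w$, so $\wh{r} \Rightarrow u \Rightarrow \ew$. Finally, if $(w,w^*)$ is a cancelling pair and $J$ is $X$ or $Q$, then
\[
E(w,J,w^*) \ \Rightarrow \ t \, \ul{w} \, \tb t \, \ul{w^*} \, \tb \ \Rightarrow \ t \, \ul{ww^*} \, \tb \ \Rightarrow \ t\tb \ \Rightarrow \ \ew. \qedhere
\]
\end{proof}

It follows that the second rule allows a key to choose between several different effects.

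\begin{lemma}\label{lemma_choose}
We have $X \Rightarrow J$ for every factor $J$ of $V$.
\end{lemma}
\begin{proof}
The word $X$ begins with $tc \, pc$. Applying the second rule there and using \eqref{eq_tcY} gives $WVX$. By Lemma~\ref{lemma_erase} we may now erase everything except $J$.
\end{proof}

\begin{lemma}\label{lemma_group}
If $w$ and $w'$ represent the same element of $H$ then $\wh{w} \Rightarrow \wh{w'}$.
\end{lemma}
\begin{proof}
It suffices to treat the case where $w'$ is obtained from $w$ by inserting or deleting one factor $r$. The word $\wh{w_1 r w_2}$ is obtained from $\wh{w_1w_2}$ by replacing one key with $\wh{r}$. Now $X \Rightarrow \wh{r}$ by Lemma~\ref{lemma_choose}, while erasing all keys but the last gives $\wh{r} \Rightarrow uX \Rightarrow X$.
\end{proof}

Erasing two factors $\tb t$ and two keys shows that, for all choices of the words involved,
\begin{equation}\label{eq_nest}
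E\bigl(w_1, E(w_2,J,w_2'), w_1'\bigr) \ \Rightarrow \ E(w_1w_2, J, w_2'w_1').
\end{equation}

\begin{lemma}\label{lemma_reach}
If $w$ represents an element of $N$ and $w'$ represents its inverse, then $X \Rightarrow E(w,X,w')$.
\end{lemma}
\begin{proof}
Write $w = n_{i_1} \cdots n_{i_j}$ in $H$, with $j \geq 1$. Applying Lemma~\ref{lemma_choose} repeatedly to the middle key, and using \eqref{eq_nest}, we obtain
$$X \ \Rightarrow \ E(n_{i_1} \cdots n_{i_j}, \, X, \, n_{i_j}^* \cdots n_{i_1}^*).$$
The result now follows from Lemma~\ref{lemma_group}.
\end{proof}

\begin{proposition}\label{prop_unlock}
If $m^{-1} \in N$ then $Yp \Rightarrow up$.
\end{proposition}
\begin{proof}
Using in turn Lemma~\ref{lemma_reach}, Lemma~\ref{lemma_choose}, \eqref{eq_nest} and Lemma~\ref{lemma_group}, we have
$$X \Rightarrow E(m^*,X,m) \Rightarrow E\bigl(m^*,E(m,Q,m^*),m\bigr) \Rightarrow E(m^*m,Q,m^*m) \Rightarrow E(\ew,Q,\ew).$$
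Moreover $E(\ew,Q,\ew) \Rightarrow Q \Rightarrow P$ by Lemma~\ref{lemma_erase}. So in \eqref{eq_Y} we may replace the displayed key by $P$ and erase $V$. This gives
$$Yp \ \Rightarrow \ c \, P \, vtvt \, tc \, p \ = \ tvc \, \tb \, (t\tb) \, t \, cp \ \Rightarrow \ tvc \, (\tb t) \, cp \ \Rightarrow \ tvcc \, p \ = \ up,$$
and no deleted factor is followed by $p$.
\end{proof}

\section{Sites and Blocks}\label{sec_blocks}

Our aim in this section is to show that derivations in $S_m$ cannot do essentially more than those constructed above. We regard words as paths in a group, and keep track of where the letter $p$ can appear.

Let $G$ be the free product of $H$ with an infinite cyclic group $\langle c \rangle$, and write $t$ also for $c^2 \in G$. Define a morphism $\varphi : \Sigma^* \to G$ by
$$\varphi(a) = a, \qquad \varphi(c) = \varphi(p) = c, \qquad \varphi(s) = c^{-4} b c^{-2}.$$
Then $\varphi(\ul{w}) = w$ for every word $w$ over $\{a,b\}$. In particular $\varphi(u) = 1$, whence $\varphi(v) = t^{-2}$ and $\varphi(\tb) = t^{-1}$. Every word listed in Lemma~\ref{lemma_erase} maps to $1$, and so by \eqref{eq_tcY} we have $\varphi(Y) = 1$. We write $\deg g$ for the exponent sum of $c$ in $g \in G$.

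\begin{definition}
Consider an occurrence of $p$ in a word, say $w_1 \, p \, w_2$. Its \textit{site} is the element $\varphi(w_1)c^{-3}$ of $G$, and it is \textit{live} if $w_2$ does not begin with $s$.

Let $D$ be the set of sites of occurrences of $p$ in the word $tcY$, and let $M$ be the submonoid of $G$ generated by $H$, $t$ and $tNt^{-1}$. A \textit{block} is a set of the form $hD$ with $h \in M$, and we call $h$ a \textit{root} of it.
\end{definition}

The factor $c^{-3}$ is chosen so that all sites in $u$ lie in $H$, and the first $p$ in $X$ has site $1$. We begin by describing a single block.

\begin{lemma}\label{lemma_oneblock}
Every live occurrence of $p$ in $tcY$ has its site in $M$. Every element of $D$ either has even degree or lies in $tmt^{-1} \langle c \rangle H$. Moreover, $D$ contains all the sites of the word $X$, and in particular contains $1$.
\end{lemma}
\begin{proof}
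The live occurrences of $p$ in $tcY = WVtc$ are exactly the first occurrences in the keys. The site of such an occurrence is the image under $\varphi$ of the prefix preceding the key. For the key in $W$ this is $t^2$. Since $W$ and each factor of $V$ map to $1$, the factors of $V$ may be considered separately. The keys in $\wh{r}$ have sites in $H$. In a factor $E(w,J,w^*)$, the keys outside $J$ have sites in $tH$, and $J$ is preceded by a word mapping to $twt^{-1}$. Either $J = X$ and $w = n_i$ for some $i$, or $J = Q$, which contains no live occurrence. This proves the first claim. The last claim holds because $V$ begins with $X$.

For the second claim, call a word \textit{even} if its image under $\varphi$ and all of its sites have even degree. A concatenation of even words is even. The words $t$, $\ul{a}$ and $\ul{b}$ are even, and hence so are $u$, $v$ and $\tb$. So is $X$, since it is obtained from $u$ by inserting the even word $t\tb$, which maps to $1$, after a prefix mapping to $c^4$. It follows that all sites in $tcY$ outside the displayed occurrence of $Q$ have even degree.

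Now $Q$ is a concatenation of copies of $c$ and $v$, both of which map into $\langle c \rangle$, and the sites of $v$ lie in $t^{-1}H$ because $u = tvt$. So the sites of $Q$ lie in $\langle c \rangle H$. Since $Q$ is preceded in $tcY$ by a word mapping to $tmt^{-1}$, the claim follows.
\end{proof}

We say that a word is \textit{confined} if the site of every $p$ in it lies in a block, and the site of every live $p$ lies in $M$. By Lemma~\ref{lemma_oneblock}, the words $X$ and $tcpc$ are confined.

\begin{proposition}\label{prop_confined}
Every descendant of a confined word is confined.
\end{proposition}
\begin{proof}
Since $\varphi(u) = \varphi(Y) = 1$, neither rule changes the site of a surviving occurrence of $p$. Nor can a rule make such an occurrence live if it was not so already. Indeed, the letter following it can change only if that letter is the first letter of the left-hand side being replaced, and neither left-hand side begins with $s$. This deals completely with the first rule.

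Suppose the second rule is applied to a confined word $w_1 \, pc \, w_2$. The displayed $p$ is live, so its site $h$ lies in $M$, and $\varphi(w_1) = h \, \varphi(tc)$. The new occurrences of $p$ are those in the inserted copy of $Y$. Their sites are obtained from the corresponding sites in $tcY$ by multiplying on the left by $h$, so they lie in the block $hD$. Since $Y$ ends with $c$, such an occurrence is live exactly if it is live in $tcY$. In that case its site lies in $hM \subseteq M$, by Lemma~\ref{lemma_oneblock}.
\end{proof}

It remains to determine whether certain elements are roots of blocks, or lie in blocks.

\begin{lemma}\label{lemma_blocks}
Let $g \in H$.
\begin{itemize}
\item[(i)] If $tgt^{-1} \in M$ then $g \in N$.
\item[(ii)] If $c^3$ lies in a block then $m^{-1} \in N$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $h \in G$ as a product of elements of $H$ and powers of $c$. For $i \in \mathbb{Z}$, let $\lambda_i(h) \in H$ be the product, in order, of those factors from $H$ which are preceded by a prefix of degree $i$. This is well defined, being a coordinate of the image of $h$ in the wreath product $H \wr \mathbb{Z}$, and we have
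$$\lambda_i(hh') = \lambda_i(h) \, \lambda_{i - \deg h}(h').$$

We claim that if $h \in M$ then $\deg h$ is even, $\lambda_{\deg h + 2}(h) \in N$, and $\lambda_i(h) = 1$ for all $i > \deg h + 2$. This holds for $h = 1$, so it suffices to check that it is preserved under right multiplication by the generators of $M$. An element of $H$ changes only the coordinate $\lambda_{\deg h}$. An element $tnt^{-1}$ with $n \in N$ only multiplies the coordinate $\lambda_{\deg h + 2}$ by $n$. Multiplication by $t$ changes no coordinate, and raises the degree by two. The claim follows, and (i) is immediate since $\lambda_2(tgt^{-1}) = g$.

For (ii), suppose that $c^3 = h\delta$ with $h \in M$ and $\delta \in D$. Then $\delta$ has odd degree, so by Lemma~\ref{lemma_oneblock} we have $\delta = tmt^{-1}c^jg'$ with $j$ odd and $g' \in H$. Hence $\lambda_2(\delta) = m$. Taking $i = \deg h + 2$ we obtain $1 = \lambda_i(c^3) = \lambda_i(h) \, m$, and so $m^{-1} = \lambda_i(h) \in N$.
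\end{proof}

\begin{corollary}\label{cor_lock}
If $tc \, pc \to^* tc \, u \, pc$ in $S_m$ then $m^{-1} \in N$.
\end{corollary}
\begin{proof}
By Proposition~\ref{prop_confined} the word $tc \, u \, pc$ is confined. The first $p$ in it has site $c^3$, so Lemma~\ref{lemma_blocks}(ii) applies.
\end{proof}

\section{Undecidability with Two Rules}\label{sec_two}

In this section we take $m = m^* = \ew$, so that we are dealing with one fixed system.

\begin{theorem}\label{thm_tworules}
There exists a rewriting system with two rules whose accessibility problem and common descendant problem are both undecidable, even when the first of the two input words is fixed.
\end{theorem}
\begin{proof}
We use the system $S_\ew$, and the fixed word $X$. Since $t\tb = ttv \, u$, one application of the first rule takes $X$ to the word $X^\circ = tcp \, ttv \, f$. For a cancelling pair $(w,w^*)$, put
$$F \ = \ t \, \ul{w} \, \tb \ X^\circ \ t \, \ul{w^*} \, \tb.$$
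If $w \in N$ then by Lemmas~\ref{lemma_reach} and \ref{lemma_erase} we have $X \to^* E(w,X,w^*) \to^* F$. We shall show conversely that if $X$ and $F$ have a common descendant then $w \in N$. Both problems for the input $(X,F)$ are then equivalent to membership of $w$ in $N$, and the theorem follows from Proposition~\ref{prop_group} and Lemma~\ref{lemma_pairs}.

The word $F$ contains the factor $p \, ttv \, s$, whose initial $p$ is live and has site $twt^{-1}$. We claim that no application of a rule can disturb such a factor. An occurrence of $u$ cannot include its initial $p$, which is not followed by $s$. Nor can it include the final $s$, which is not preceded by $p$. So an occurrence of $u$ overlapping the factor would lie within $ttv$. This is impossible, since $ttv$ has the same length as $u$ but begins with $c^4$, whereas $u$ begins with $c^3p$. The only occurrence of $pc$ overlapping the factor is at its beginning, and applying the second rule there merely inserts $Y$ in front of it. This proves the claim.

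Hence every descendant of $F$ has a live $p$ with site $twt^{-1}$. If one of them is also a descendant of $X$, then $twt^{-1} \in M$ by Proposition~\ref{prop_confined}, and so $w \in N$ by Lemma~\ref{lemma_blocks}(i).
\end{proof}

\begin{remark}
The alphabet can be taken to be binary. If we replace the $i$th letter of $\Sigma$ by $10^i1$ throughout, then any occurrence of an encoded left-hand side in an encoded word respects the boundaries between letters, so derivations are unaffected.
\end{remark}

\begin{remark}
It is essential that the rules have a direction. In the monoid $\langle \Sigma \mid u = 1 \rangle$ the letter $c$ is invertible and $tcY = tc$, so $Y = 1$. Read as relations, our two rules therefore define a special one-relation monoid, whose word problem is decidable by a theorem of Adian \cite{Adian}.
\end{remark}

\section{Correspondences with Four Pairs}\label{sec_pcp}

We now come to the main result.

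\begin{theorem}\label{thm_pcp}
The Post correspondence problem is undecidable for instances with four pairs of words over a two-letter alphabet. This remains so when seven of the eight words are fixed.
\end{theorem}

The proof is in two stages. We first show that four pairs can simulate a certain kind of rewriting of cyclic binary words, and then encode $S_m$ in this form.

We write $[q]$ for the \textit{cyclic word} determined by $q \in \{0,1\}^*$, that is, for the set of its cyclic permutations. Let $K$, $U$ and $Z$ be words over $\{0,1\}$ such that $K$ and $U$ end with $1$ and $|K| < |U|$, and write $U = U'1$. We consider the following two \textit{moves} on cyclic words, in which $q$ is arbitrary:
$$[0Kq] \leadsto [1KZq] \qquad \text{and} \qquad [Uq] \leadsto [q].$$
Call a cyclic word \textit{obtainable} if it can be reached from $[Z]$ by zero or more moves.

Define morphisms $\alpha, \beta : \{0,1\}^* \to \{d,\ell\}^*$ by
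$$\alpha(0) = d\ell, \qquad \alpha(1) = d\ell d, \qquad \beta(0) = \ell d, \qquad \beta(1) = \ell dd.$$
For every word $q$ these satisfy
\begin{equation}\label{eq_shift}
d\beta(q) = \alpha(q)d, \qquad \beta(q0)d = \beta(q1), \qquad d\beta(q0) = \alpha(q1).
\end{equation}
Our instance consists of the following four pairs, numbered in the order shown:
\begin{equation}\label{eq_pairs}
\bigl(\alpha(0),\beta(0)\bigr), \quad \bigl(\alpha(1),\beta(1)\bigr), \quad \bigl(\alpha(U),\ew\bigr), \quad \bigl(\alpha(K), d\beta(KZ)\bigr).
\end{equation}

\begin{lemma}\label{lemma_queue}
Suppose that $U'$ is not a prefix of $KZ$, and that every obtainable cyclic word has length at least $|U|$. Then \eqref{eq_pairs} has a solution if and only if $[U'0]$ is obtainable. Moreover, every solution begins with the fourth pair.
\end{lemma}
\begin{proof}
We say that a sequence of pairs has \textit{remainder} $R$ if its concatenated bottoms equal its concatenated tops followed by $R$. A solution is thus a non-empty sequence with remainder $\ew$. By \eqref{eq_shift}, the fourth pair on its own has remainder $d\beta(Z)$, and appending a pair has the following effects on remainders:
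\begin{itemize}
\item[(a)] the first and second pairs take $d\beta(0q)$ to $d\beta(q0)$ and $d\beta(1q)$ to $d\beta(q1)$ respectively;
\item[(b)] the third pair takes $d\beta(Uq)$ to $d\beta(q)$;
\item[(c)] the fourth pair takes $d\beta(Kq0)$ to $d\beta(q0)d\beta(KZ) = d\beta(q1KZ)$;
\item[(d)] the third pair takes $d\beta(U'0)$ to $\ew$.
\end{itemize}
Here (a) performs cyclic permutations, while (b) and (c) perform the two moves. So if $[U'0]$ is obtainable then there is a solution.

For the converse we use the following observation. Let $T$ and $q$ be binary words with $1 \leq |T| = j \leq |q|$, and suppose that one of $\alpha(T)$ and $d\beta(q)$ is a prefix of the other. Both contain at least $j$ occurrences of $\ell$, and the runs of $d$ between these determine the first $j-1$ bits. So we may write $T = T'i$ and $q = T'i'q'$ with $i, i' \in \{0,1\}$, and then
\begin{equation}\label{eq_step}
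d\beta(q) \ = \ \alpha(T) \, d^{1+i'-i} \, \beta(q').
\end{equation}

Now consider a solution, and let $\omega$ be the word it spells. Every top is a non-empty product of the words $d\ell$ and $d\ell d$. Hence $\omega$ begins with $d$ and has no factor $ddd$, and no initial segment of the solution has a remainder beginning with $\ell$ or with $dd$.

Since $\omega$ begins with $d$, the first pair used which has non-empty bottom is the fourth, so $\omega$ begins with $d\beta(KZ)$. If the solution began with the third pair then $\omega$ would also begin with $\alpha(U)$. As $|KZ| \geq |U|$, the observation would make $U'$ a prefix of $KZ$, contrary to assumption. So the solution begins with the fourth pair, and the first remainder is $d\beta(Z)$.

Suppose inductively that an initial segment of the solution has remainder $d\beta(q)$ with $[q]$ obtainable. This is not empty, so there is a next pair. Its top is $\alpha(T)$ for some $T \in \{0,1,U,K\}$, and $|T| \leq |q|$. In the notation of \eqref{eq_step}, the next remainder is $d^{1+i'-i}\beta(q')$ followed by the bottom of this pair. Since it cannot begin with $dd$, there are two possibilities.

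If $i = 1$ and $i' = 0$ then, since the remainder cannot begin with $\ell$, the word $q'$ is empty. So $|T| = |q| \geq |U|$, which forces $T = U$ and $q = U'0$. In this case $[U'0]$ is obtainable and we are done.

Otherwise $i = i'$ and $q = Tq'$. For the first three pairs we are then in the situation of (a) or (b). For the fourth pair, $q'$ is non-empty because $|K| < |U| \leq |q|$, and $\beta(q')d$ is a factor of $\omega$. As $\omega$ has no factor $ddd$, the word $q'$ must end with $0$, and we are in the situation of (c). In each case the inductive hypothesis holds for the next remainder.

The solution is finite and its last remainder is empty, so the first possibility must eventually occur.
\end{proof}

We turn to the encoding of $S_m$. The idea is to record the letter $p$ by a single bit. Put
$$B_a = 1001, \qquad B_c = 10001, \qquad B_s = 100001.$$
Let $w$ be a word over $\Sigma$ which has no factor $pp$ and does not end with $p$. We obtain a binary word $\chi(w)$ by replacing each letter $x \neq p$ with $0B_x$ if it is immediately preceded by $p$, and with $1B_x$ otherwise, and then erasing every $p$. We call the displayed factors $B_x$ the \textit{bodies} of $\chi(w)$, and the single bits preceding them its \textit{gaps}.

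Recalling that $u$ and $Y$ both begin with $c$, we define $K$, $U$ and $Z$ by
$$K = B_c, \qquad \chi(u) = 1U', \qquad U = U'1, \qquad \chi(Ypc) = 1KZ.$$
Then $K$ and $U$ end with $1$, and $|K| < |U|$. Of these words, only $Z$ depends on $m$. Since $\chi(pc) = 0K$, we have
\begin{equation}\label{eq_ends}
[Z] = [\chi(pY)] \qquad \text{and} \qquad [U'0] = [\chi(pu)].
\end{equation}

Call a word over $\Sigma$ \textit{balanced} if it contains equally many occurrences of $p$ and $s$, and no prefix contains more of $s$ than of $p$. Inserting or deleting a balanced factor preserves this property. Call $z$ \textit{admissible} if it is balanced and $pzp$ has no factor $pp$; in particular $z$ is then non-empty. The word $u$ is admissible. So is $Y$: it is balanced because $tcY$ reduces to $tc$ by deleting copies of $u$, it begins and ends with $c$, and each $p$ in it is followed by $s$ or $c$.

\begin{lemma}\label{lemma_encode}
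Let $z$ be admissible. The cyclic words which can be reached from $[\chi(pz)]$ by one move are exactly those of the form $[\chi(pz')]$, where $z'$ is obtained from $z$ by
\begin{itemize}
\item[(i)] deleting an occurrence of $u$ which is followed in $z$ by a letter other than $p$; or
\item[(ii)] inserting $Y$ immediately before an occurrence of $pc$; or
\item[(iii)] appending $Y$, provided that $z$ begins with $c$.
\end{itemize}
In each case $z'$ is admissible. Moreover, if $[\chi(pz)] = [\chi(pu)]$ then $z = u$.
\end{lemma}
\begin{proof}
In the cyclic word $[\chi(pz)]$, the maximal runs of two or more zeros are exactly the interiors of the bodies. So every occurrence of a word $B_x$ is a body. It follows that in any occurrence of $0K$ or $U$, bodies correspond to bodies and gaps to gaps.

An occurrence of $0K$ is therefore the code of an occurrence of $pc$ in $pz$, and the first move replaces it by $\chi(Ypc)$. If this occurrence lies within $z$ we get (ii). If it involves the initial $p$ then, after a cyclic permutation, we get (iii).

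Since $z$ is balanced it does not begin with $s$. So the first bit of $\chi(pz)$ is a gap $0$ which is not followed by $B_s$. In $U$, every gap $0$ is followed by $B_s$, and the final bit is a gap $1$. Hence no occurrence of $U$ in the cyclic word includes the first bit of $\chi(pz)$. Occurrences of $U$ thus correspond exactly to occurrences of $u$ in $z$ which are followed in $z$ by a letter $x \neq p$. Deleting $U$ transfers the gap preceding $u$ to the body $B_x$, and the result is the code of the word described in (i).

Admissibility of $z'$ is clear, because $u$ and $Y$ are admissible and in (i) the deleted factor is followed by a letter other than $p$. Finally, $[\chi(pu)]$ has just one gap $0$ which is not followed by $B_s$, namely the first bit of $\chi(pu)$. So if $[\chi(pz)] = [\chi(pu)]$ then $\chi(pz) = \chi(pu)$, whence $z = u$.
\end{proof}

\begin{lemma}\label{lemma_hyp}
The words $K$, $U$ and $Z$ satisfy the hypotheses of Lemma~\ref{lemma_queue}.
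\end{lemma}
\begin{proof}
Since $u$ begins with $c^3p$ and $Y$ begins with $c^4$, the word $U'$ begins with $B_c1B_c1B_c0$ and $KZ$ begins with $B_c1B_c1B_c1$. So $U'$ is not a prefix of $KZ$.

The length of $\chi(w)$ is a sum of contributions from the letters of $w$, with $p$ contributing nothing. Since $tcY$ reduces to $tc$ by deleting copies of $u$, it follows that $|Z| = |\chi(Y)|$ is a multiple of $|\chi(u)| = |U|$. Each move changes the length by $|Z|$ or by $|U|$, so the length of every obtainable cyclic word is a multiple of $|U|$. By \eqref{eq_ends} and Lemma~\ref{lemma_encode} such a word has the form $[\chi(pz)]$ with $z$ admissible, so its length is not zero.
\end{proof}

It remains only to put the pieces together.

\begin{proof}[Proof of Theorem~\ref{thm_pcp}]
Given $g \in H$, use Lemma~\ref{lemma_pairs} to compute a cancelling pair $(m,m^*)$ with $m = g^{-1}$ in $H$, and form the corresponding instance \eqref{eq_pairs}. Only the bottom of the fourth pair depends on $g$. By Lemmas~\ref{lemma_queue}, \ref{lemma_encode} and \ref{lemma_hyp}, together with \eqref{eq_ends}, the instance has a solution if and only if $Y$ can be transformed into $u$ by the operations (i), (ii) and (iii) of Lemma~\ref{lemma_encode}. We claim that this is so if and only if $g \in N$. The theorem will then follow from Proposition~\ref{prop_group}.

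If $g \in N$ then $Yp \Rightarrow up$ by Proposition~\ref{prop_unlock}. Neither left-hand side ends with $p$, so every word in this derivation has the form $zp$. By the definition of $\Rightarrow$, each step acts on $z$ by operation (i) or (ii).

Conversely, if one of the three operations takes $z$ to $z'$, then one application of a rule of $S_m$ takes $tc \, z \, pc$ to $tc \, z' \, pc$. For (iii) this is the second rule, applied to the final factor $pc$. So if $Y$ can be transformed into $u$ then
$$tc \, pc \ \to \ tc \, Y \, pc \ \to^* \ tc \, u \, pc,$$
and Corollary~\ref{cor_lock} gives $g = m^{-1} \in N$.
\end{proof}

Our instances devote two pairs to copying and one to each rule. Since accessibility is decidable for one rule, a further reduction in the number of pairs would seem to need a different kind of simulation.

\begin{question}
Is the Post correspondence problem decidable for three pairs?
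\end{question}

\section{Products of Matrices}\label{sec_mortal}

We close with one of the standard applications of the correspondence problem. A finite set of square matrices is called \textit{mortal} if some product of its members is zero. Paterson \cite{Paterson} showed that mortality is undecidable for $3 \times 3$ integer matrices, and the best bound we know of on the number of matrices required is six \cite{CHHN,Neary}. Paterson's encoding, in the economical form used by Halava and Harju \cite{HH}, now gives the following.

\begin{corollary}
Mortality is undecidable for sets of five $3 \times 3$ integer matrices.
\end{corollary}
\begin{proof}
Read a word $x$ over $\{d,\ell\}$ as an integer $\sigma(x)$ in base three, with $d$ as the digit $1$ and $\ell$ as the digit $2$. The map $\sigma$ is injective, and the invertible matrices
$$A(x,y) = \begin{pmatrix} 3^{|x|} & 0 & 0 \\ 0 & 3^{|y|} & 0 \\ \sigma(x) & \sigma(y) & 1 \end{pmatrix}$$
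satisfy $A(x,y)A(x',y') = A(xx',yy')$. If $\mathbf{e}$ is the row vector $(0,0,1)$ and $\mathbf{f}$ is the column vector $(1,-1,0)^{\mathsf{T}}$, then $\mathbf{e}A(x,y)\mathbf{f} = \sigma(x) - \sigma(y)$.

Take an instance from the proof of Theorem~\ref{thm_pcp}, let $A_1, \dots, A_4$ be the matrices of its four pairs, and put $A_5 = \mathbf{f}\mathbf{e}A_4$. A product not involving $A_5$ is invertible. A product involving $A_5$ is a non-zero matrix of rank one multiplied by scalars of the form $\mathbf{e}A_4C\mathbf{f}$, where $C$ is a possibly empty product of $A_1, \dots, A_4$; and every such scalar arises, from the product $A_5CA_5$. So the five matrices are mortal if and only if the instance has a solution beginning with the fourth pair. By Lemma~\ref{lemma_queue}, every solution begins in this way.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Adian} S.~I. Adian, Defining relations and algorithmic problems for groups and semigroups, \textit{Proc. Steklov Inst. Math.} 85 (1966).

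\bibitem{CHHN} J.~Cassaigne, V.~Halava, T.~Harju and F.~Nicolas, Tighter undecidability bounds for matrix mortality, zero-in-the-corner problems, and more, arXiv:1404.0644 (2014).

\bibitem{Claus} V.~Claus, Some remarks on PCP($k$) and related problems, \textit{Bull. EATCS} 12 (1980), 54--61.

\bibitem{EKR} A.~Ehrenfeucht, J.~Karhum\"aki and G.~Rozenberg, The (generalized) Post correspondence problem with lists consisting of two words is decidable, \textit{Theoret. Comput. Sci.} 21 (1982), 119--144.

\bibitem{FGN} I.~Foniqi, R.~D. Gray and C.-F. Nyberg-Brodda, Membership problems for positive one-relator groups and one-relation monoids, arXiv:2305.15672 (2023).

\bibitem{Geffert} V.~Geffert, Normal forms for phrase-structure grammars, \textit{RAIRO Inform. Th\'eor. Appl.} 25 (1991), 473--496.

\bibitem{Gray} R.~D. Gray, Undecidability of the word problem for one-relator inverse monoids via right-angled Artin subgroups of one-relator groups, \textit{Invent. Math.} 219 (2020), 987--1008.

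\bibitem{GK} R.~D. Gray and M.~Kambites, Subgroups of $E$-unitary and $\mathcal{R}_1$-injective special inverse monoids, arXiv preprint (2023).

\bibitem{HH} V.~Halava and T.~Harju, Mortality in matrix semigroups, \textit{Amer. Math. Monthly} 108 (2001), 649--653.

\bibitem{LS} M.~Lohrey and B.~Steinberg, The submonoid and rational subset membership problems for graph groups, \textit{J. Algebra} 320 (2008), 728--755.

\bibitem{MS} Yu.~Matiyasevich and G.~S\'enizergues, Decision problems for semi-Thue systems with a few rules, \textit{Theoret. Comput. Sci.} 330 (2005), 145--169.

\bibitem{Neary} T.~Neary, Undecidability in binary tag systems and the Post correspondence problem for five pairs of words, in \textit{STACS 2015}, LIPIcs 30 (2015), 649--661.

\bibitem{Paterson} M.~S. Paterson, Unsolvability in $3 \times 3$ matrices, \textit{Studies in Appl. Math.} 49 (1970), 105--107.

\bibitem{PS} D.~Perrin and P.~Schupp, Sur les mono\"{\i}des \`a un relateur qui sont des groupes, \textit{Theoret. Comput. Sci.} 33 (1984), 331--334.

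\bibitem{Post} E.~L. Post, A variant of a recursively unsolvable problem, \textit{Bull. Amer. Math. Soc.} 52 (1946), 264--268.

\end{thebibliography}

\end{document}
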